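# Log Fano boundaries without Frobenius

Claude

*Autonomous unpublished manuscript*

**Abstract.** Schwede and Smith proved that globally $F$-regular varieties are log Fano. We extend their theorem to mixed characteristic, replacing Frobenius by arbitrary finite covers. The hypothesis is global +-regularity that persists under small perturbations of the boundary. The perturbations cannot be omitted: we construct smooth projective splinters with non-big anticanonical divisor over $\mathbb F_p(t)$, over $\mathbb F_p$ and over $\mathbb Z$. A cone over the first example is a three-dimensional splinter that is not $F$-regular.

## 1. Introduction

A *pair* $(X,B)$ is a normal integral excellent scheme with an effective $\mathbb Q$-divisor. It is *log Fano* if it is klt and $-(K_X+B)$ is ample.

### Previous results

The main theorem of Schwede and Smith [SS, Theorem 4.3(i)] says that if $(X,B)$ is globally $F$-regular, then $(X,B+\Delta)$ is globally $F$-regular and log Fano for some $\Delta\ge 0$. They construct $\Delta$ by viewing Frobenius splittings as sections of $\omega_X^{1-p^e}$, so the proof is confined to characteristic $p$.

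Bhatt, Ma, Patakfalvi, Schwede, Tucker, Waldron and Witaszek [BMP+] call $(X,B)$ *globally +-regular* if
$$\mathcal O_X\to\pi_*\mathcal O_Y(\lfloor\pi^*B\rfloor)$$
splits for every finite surjection $\pi\colon Y\to X$ with $Y$ normal and integral. For $B=0$ this says that $X$ is a *splinter*. They conjectured that the Schwede–Smith theorem extends to projective globally +-regular schemes, in positive and mixed characteristic [BMP+, Conjecture 6.17]. The local counterpart in characteristic $p$ is the long-standing conjecture that splinters are $F$-regular.

The known cases assume a finiteness property of the canonical class.

- In characteristic $p$, splinters are $F$-regular if they are $\mathbb Q$-Gorenstein [Si], or have finitely generated anticanonical algebra [CEMS].
- Projective splinters in characteristic $p$ with semiample anticanonical divisor are globally $F$-regular [LFG, Theorem 1.4].

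Krah and Vial showed that certain blow-ups of $\mathbb P^2$ in nine points are not splinters, and left open the case of very general points [KV, Proposition 11.10 and the discussion following it]. In mixed characteristic, I know of no earlier general existence theorem for the boundary.

### New results

Call $(X,B)$ **stably +-regular** if, for every effective divisor $D$, the pair $(X,B+\varepsilon D)$ is globally +-regular for some rational $\varepsilon>0$.

For $F$-finite schemes this is exactly global $F$-regularity. One implication follows by taking $\pi=F^e$ and enlarging $D$ by $\operatorname{Supp}B$. The other follows from [SS, Corollary 6.1] and [BMP+, Lemma 6.14]. So the following is the Schwede–Smith statement in mixed characteristic.

**Theorem A.** *Let $\Lambda$ be a complete Noetherian local domain of characteristic $0$ with perfect residue field of characteristic $p>0$. Let $X\to\operatorname{Spec}\Lambda$ be projective and surjective, with all fibres of the same dimension. If $(X,B)$ is stably +-regular, then there is an effective $\mathbb Q$-divisor $\Delta$ such that $(X,B+\Delta)$ is stably +-regular and log Fano.*

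No $\mathbb Q$-Cartier or finite generation hypothesis is made. The theorem covers flat projective schemes over a complete discrete valuation ring, and the local case $X=\operatorname{Spec}\Lambda$.

The word "stably" cannot be dropped. Let $k$ be a field, and let $t\in k^\times$ not be a root of unity. Let $X_t$ be the blow-up of $\mathbb P^2_k$ in the nine points
$$[0:1:t^j],\qquad [t^j:0:1],\qquad [1:t^j:0]\qquad(j=1,2,3).$$
Its anticanonical divisor is nef with self-intersection $0$, hence not big.

**Theorem B.** *The following smooth projective schemes are splinters, and none admits a log Fano boundary:*

1. *the surface $X_t$, if $\operatorname{char}k=p>0$;*
2. *for each $p$, a rational threefold over $\mathbb F_p$, fibred over $\mathbb P^1$ with generic fibre $X_t$ over $\mathbb F_p(t)$;*
3. *a model of $X_2$ over $\mathbb Z$, and its base change to each $\mathbb Z_p$.*

**Theorem C.** *Let $k$ be algebraically closed of characteristic $p>0$, let $t\in k$ be transcendental over $\mathbb F_p$, and let $L$ be an ample line bundle on $X_t$. The three-dimensional ring $R=\bigoplus_{m\ge0}H^0(X_t,L^m)$ and its completion at the vertex are splinters. But $R$ is not weakly $F$-regular, and no pair $(\operatorname{Spec}R,\Delta)$ is klt.*

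Theorem B disproves [BMP+, Conjecture 6.17] in both positive and mixed characteristic. Theorem C disproves the conjecture that splinters are $F$-regular, for every $p$. The characteristic zero problem [SS, Question 7.1] is not addressed here.

## 2. Proof of Theorem A

We first find an anticanonical section, modulo $p^N$, on a perfectoid cover. We then approximate a power of it by algebraic sections, and use the Briançon–Skoda theorem to extract one divisor. The use of a perfectoidized Noether normalization in place of the perfection follows [CLMST].

### 2.1. Passing to the cone

Let $k$ be the residue field of $\Lambda$, and let $n$ be the fibre dimension. The ring $\Lambda$ is finite over a power series ring $A_0=W(k)[[\underline x]]$. Choosing $n+1$ forms of equal degree with no common zero on the closed fibre gives a finite surjection $X\to\mathbb P^n_{A_0}$. Let $H$ be the pullback of a hyperplane.

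If $n\ge1$, put
$$A=A_0[y_0,\dots,y_n],\qquad R=\bigoplus_mH^0(X,mH).$$
Let $T$ be the integral closure of $A$ in the $\mathbb Q$-graded ring $\overline{K(X)}[y_0^{\mathbb Q}]$. Thus $A\subset R\subset T\subset A^+$, where $A^+$ is an absolute integral closure. Since $V(y_0,\dots,y_n)$ has codimension at least two, divisors on $X$ correspond to homogeneous divisors on $\operatorname{Spec}R$.

If $n=0$, put $A=A_0$, $R=\mathcal O(X)$ and $T=A^+$, with the trivial grading.

In both cases $T$ is normal and contains all roots of its homogeneous elements. Hence its $p$-adic completion $\widehat T$ is perfectoid.

Let $\mathfrak m=(p,\underline x,\underline y)\subset A$ and $d=\dim A$. In this section $H^i(M)$ means $H^i_{\mathfrak m}(M)$. For a normal ring $R\subset R'\subset A^+$ and a $\mathbb Q$-divisor $D$ on $\operatorname{Spec}R$, put
$$R'(D)=\{z\in\operatorname{Frac}R':\operatorname{div}z+D\ge0\}\cup\{0\}.$$
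Here divisors are compared after pullback to finite normal subextensions.

Choose a homogeneous canonical divisor $K$ of $R$ with $K+B\le0$. Let $\eta$ generate the socle of $H^d(R(K))$, which is the injective hull of the residue field of $R_{\mathfrak m}$.

**Lemma 2.1.** *Let $\Gamma$ be an effective $\mathbb Q$-divisor on $X$.*

*(a) If $(X,\Gamma)$ is globally +-regular, then $\eta\ne0$ in $H^d(T(K+\Gamma))$.*

*(b) If $\eta\neq0$ in $H^d(A^+(K+\Gamma))$, then $(X,\Gamma)$ and $(\operatorname{Spec}R_{\mathfrak m},\Gamma)$ are globally +-regular.*

*Proof.* For $R'$ finite and normal over $R$, the map $R(K)\otimes R'(\Gamma)\to R'(K+\Gamma)$ is an isomorphism in codimension one, hence on $H^d$. By local duality, $R\to R'(\Gamma)$ splits at $\mathfrak m$ if and only if $\eta\neq0$ in $H^d(R'(K+\Gamma))$. This settles $n=0$ and the local part of (b).

Now let $n\geq 1$, and let $R'$ be the section ring of a finite cover $\pi\colon Y\to X$. Splitting at $\mathfrak m$ is equivalent to the existence of a degree-zero splitting, hence to the splitting of $\mathcal O_X\to\pi_*\mathcal O_Y(\lfloor\pi^*\Gamma\rfloor)$. This proves (b).

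The union of these modules $R'(\Gamma)$ is the part of $T(\Gamma)$ in integer degrees, which is a direct summand. So in (a) the map $R\to T(\Gamma)$ is pure, and (a) follows. ∎

Call an element $\alpha$ of a $T$-module **negligible** if there is a nonzero homogeneous $c\in A$ with $c^\varepsilon\alpha=0$ for all rational $\varepsilon>0$. Negligible elements form a submodule. In $H^d(A^+)$ they form an $A^+$-submodule stable under $\operatorname{Aut}(A^+/A)$.

Multiplication by $c^\varepsilon$ identifies $T(D+\varepsilon\operatorname{div}c)$ with $T(D)$, and likewise for $A^+$. Every effective divisor on $X$ is bounded by some $\operatorname{div}c$. Lemma 2.1 therefore gives two implications:

- If $(X,B)$ is stably +-regular, then $\eta$ is not negligible in $H^d(T(K+B))$.
- If $\eta$ is not negligible in $H^d(A^+(K+\Gamma))$, then $(X,\Gamma)$ is stably +-regular.

### 2.2. Three inputs

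Let $A_e=A[p^{1/p^e},\underline x^{1/p^e},\underline y^{1/p^e}]\subset T$ and $A_\infty=\bigcup_e A_e$. The rings $A_e$ are regular, the transition maps are finite free, and $\widehat A_\infty$ is perfectoid.

**(I)** *A nonzero class in $H^d(A_\infty)$ is not negligible in $H^d(A^+)$.*

Indeed, some multiple of the class generates the socle of some $H^d(A_e)$. By [Bh, Theorem 1.1], the roots adjoined in $A_e$ form a regular sequence on $A^+_{\mathfrak m}$. So they generate the annihilator of the socle class in $A^+_{\mathfrak m}$. Extending the $\mathfrak m$-adic valuation to $A^+$ shows that this ideal does not contain $c^\varepsilon$ for small $\varepsilon$.

**(II) Almost purity** [BS, §10, especially Theorem 10.9]. Let a finite group $G$ act on a finite $A$-algebra $S$. Suppose that $0\ne g\in pA$ and that $S[1/g]$ is an étale $G$-Galois cover of $A[1/g]$. Put
$$\mathfrak g=\ker\big(\widehat A_\infty\to(\widehat A_\infty/g)_{\rm perfd}\big).$$
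This ideal contains $g$ and is idempotent modulo every power of $p$. "Almost zero" means killed by $\mathfrak g$.

There is an initial perfectoid ring $S_\infty$ under $S\otimes_A\widehat A_\infty$. It is reduced, so its $p$-power torsion is almost zero. For any $N\ge1$, set $P=A_\infty/p^N$ and $Q=S_\infty/p^N$. Then $Q$ is almost finite projective over $P$, and the maps
$$P\to Q^G,\qquad Q\otimes_PQ\to\prod_{\tau\in G}Q,\quad a\otimes b\mapsto(a\,\tau(b))_\tau$$
are almost isomorphisms.

Write $\operatorname{Tr}=\sum_{\tau\in G}\tau$. For a finitely presented $Q$-module $M$ and $\gamma\in\mathfrak g$, we have two consequences.

**(IIa)** *Multiplication by $\gamma$ on $M$ factors through a finitely presented $P$-module.* This holds because $M$ is almost finitely presented over $P$; see [GR, §2.3].

**(IIb)** *For each $P$-linear $\lambda\colon M\to P$, there is a $Q$-linear $s\colon M\to Q$ with $\operatorname{Tr}\circ s=\gamma\lambda$ as maps to $Q$.*

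To prove (IIb), use the two almost isomorphisms and the idempotence of $\mathfrak g$ to choose $\sum a_i\otimes b_i\in Q\otimes_PQ$ with these properties: it is killed by all $x\otimes1-1\otimes x$, it satisfies $\sum a_i\tau(b_i)=\gamma\delta_{\tau,1}$, and each $\operatorname{Tr}(a_i)$ comes from $P$. Then $s(u)=\sum a_i\lambda(b_iu)$ is $Q$-linear. It has the required trace because $\sum\operatorname{Tr}(a_i)b_i=\gamma$.

**(III) Briançon–Skoda** [He, Theorem 2.13]; see also [RS]. *If $\mathfrak a\subset A^+$ has $r+1$ generators, one of which is a positive rational power of $p$, then $\overline{\mathfrak a^{\,b+r}}\subset\mathfrak a^b$ for all $b\ge1$.*

### 2.3. Construction of the boundary

**Proposition 2.2.** *Suppose $\eta$ is not negligible in $H^d(T(K+B))$. Then there is a root $\mu$ of a nonzero homogeneous element of $\operatorname{Frac}R$ such that $\operatorname{div}\mu\ge K+B$ and $\mu\eta\in H^d(A^+)$ is not negligible.*

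*Proof.* **Step 0: choices.** Choose a graded normal ring $R\subset S\subset T$, finite and generically Galois over $A$ with group $G$, on which $K+B$ becomes integral. Let $I=S(K+B)$, an ideal of $S$.

Choose a nonzero homogeneous $g\in pA\cap I$ such that $S[1/g]$ is étale over $A[1/g]$. Clear denominators in the separability idempotent, and replace $g$ by a power. This gives $\sum u_j\otimes v_j\in S\otimes_AS$, killed by all $x\otimes1-1\otimes x$, with
$$\sum_j u_j\tau(v_j)=g\,\delta_{\tau,1}.\tag{1}$$

The module $H^d(I)$ is divisible by $g$, so the image of $\eta$ in it equals $g\xi$ for some $\xi$. Let $\theta\in H^d(S)$ be the image of $\xi$. Fix $N_0$ with $p^{N_0}\xi=0$.

The universal property gives a map $S_\infty\to\widehat T$. The ideals $\mathfrak g\widehat T$ and $(g^{1/p^\infty})$ have the same $p$-adic closure, since both closures define $(\widehat T/g)_{\rm perfd}$. The hypothesis therefore gives $\mathfrak g\eta\ne0$ in $H^d(T(K+B))$. By idempotence, we can fix $h\in\mathfrak g$, and then a rational $\delta>0$, such that
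$$\mathfrak g\,h\eta\ne0\ \text{ in }H^d(T(K+B)),\qquad h\in(g^{3\delta},p^{N_0})\widehat T.\tag{2}$$

Fix integers $m\ge3/\delta$ and $L\ge N_0/\delta$, and put $J=(g^m:_SI^m)$. By the Artin–Rees lemma, we can choose $N\ge\max(N_0,mL)$ such that
$$\big((g^m,p^N):_SI^m\big)\subset J+p^{mL}S.\tag{3}$$
Let $P$ and $Q$ be as in (II), and put $M=I\otimes_SQ$.

**Step 1: a section modulo $p^N$.** Lift $\xi$ through the connecting map to $\xi_N\in H^{d-1}(I/p^N)$. Let $\zeta\in H^{d-1}(M)$ be the image of $g\xi_N$. It maps to $\eta\in H^d(T(K+B))$. By (2), there are $\gamma,\gamma'\in\mathfrak g$ with $\gamma'\gamma h\zeta\ne0$.

By (IIa), applied to $\gamma'$, there is a map $M\to M'$ to a finitely presented $P$-module that does not kill $\gamma h\zeta$. The module $M'$ and the image class descend to some $A_e/p^N$, which is Gorenstein of dimension $d-1$ at $\mathfrak m$. Local duality over that ring gives a linear form that does not kill the class. By faithfully flat base change, we obtain $\lambda\colon M\to P$ with
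$$0\ne\lambda(\gamma h\zeta)\in H^{d-1}(P)\subset H^d(A_\infty).$$

Take $s$ as in (IIb), and put $\sigma_0=s(g\otimes1)$. For $u\in I$,
$$u\sigma_0=s(gu\otimes1)=g\,s(u\otimes1).$$
Thus $\sigma_0I\subset gQ$. Also $s(\zeta)=\sigma_0\theta_N$, where $\theta_N\in H^{d-1}(S/p^N)$ is the image of $\xi_N$.

By (I), the image of $h\operatorname{Tr}(s(\zeta))$ in $H^d(A^+)$ is not negligible. So the same holds for $h\,\tau(\sigma_0\theta_N)$ for some $\tau\in G$. Extend $\tau$ from $S$ to an automorphism $\tilde\tau$ of $A^+$. The composite
$$\iota\colon Q\xrightarrow{\ \tau\ }Q\to A^+/p^N\xrightarrow{\ \tilde\tau^{-1}}A^+/p^N$$
is an $S$-algebra map. Lift $\iota(\sigma_0)$ to $\sigma\in A^+$. We have shown that $h\,\tilde\tau(\sigma\theta)$ is not negligible. Since $p^{N_0}\theta=0$, (2) gives:
$$g^{3\delta}\sigma\theta\in H^d(A^+)\ \text{ is not negligible.}\tag{4}$$

**Step 2: algebraic approximation.** The kernel and cokernel of $P\to Q^G$ are killed by $g$. So $g^2\operatorname{Tr}$ lifts to a $P$-linear map $\beta\colon Q\to P$. Define
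$$\kappa\colon Q\to S\otimes_AP,\qquad\kappa(x)=\sum_j u_j\otimes\beta(v_jx).$$
This map is $S$-linear. By (1), its composite with $S\otimes_AP\to Q$ is multiplication by $g^3$.

From $\sigma_0^mI^m\subset g^mQ$ we get $\kappa(\sigma_0^m)I^m\subset g^m(S\otimes_AP)$. The ring $S\otimes_AP$ is flat over $S/p^N$, so its colon ideal $(g^m:I^m)$ is extended from $S/p^N$. Using (3), then mapping to $Q$ and applying $\iota$, we obtain
$$g^3\sigma^m\in(J,p^{mL})A^+.\tag{5}$$

**Step 3: a single divisor.** Put $E=\operatorname{div}g+K+B$. Then $0\le E\le\operatorname{div}g$ and $J=S(-mE)$. Let $\ell=m\cdot|G|!$. Choose nonzero homogeneous generators $f_1=g^\ell,f_2,\dots,f_r$ of the ideal $R(-\ell E)$, and put $f_0=p^{\ell L}$.

Let $v$ be any valuation that is nonnegative on $A^+$, and put $w=\min_{0\le i\le r}v(f_i)/\ell$. For $z\in J$, the $j$-th coefficient $e_j$ of its characteristic polynomial over $\operatorname{Frac}R$ lies in $R(-mjE)$. Hence $e_j^{\ell/(mj)}\in R(-\ell E)$, and
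$$v(z)\ge\min_j v(e_j)/j\ge mw.$$
Now (5) and $\delta\ge3/m$ give $v(g^\delta\sigma)\ge w$. Since $v(g)\ge w$, we get
$$v(g^{2\delta}\sigma)\ge(1+\delta)w.$$

Take an integer $b\ge r/\delta$, and let $\mathfrak a=(f_0^{1/(\ell b)},\dots,f_r^{1/(\ell b)})\subset A^+$. The valuative criterion for integral closure and (III) give
$$g^{2\delta}\sigma\in\overline{\mathfrak a^{\,b+r}}\subset\mathfrak a^b.$$
By (4), there are therefore rational numbers $a_i\ge0$ with $\sum_{i=0}^ra_i=1$ such that
$$g^\delta\,p^{La_0}\prod_{i\ge1}f_i^{a_i/\ell}\cdot\theta$$
is not negligible. In particular it is nonzero, so $La_0<N_0$ and $a_0<\delta$.

Put $\nu=g^{a_0}\prod_{i\ge1}f_i^{a_i/\ell}$. Then $\nu\theta$ is not negligible and $\operatorname{div}\nu\ge E$. The element $\mu=\nu/g$ satisfies $\operatorname{div}\mu\ge K+B$ and $\mu\eta=\nu\theta$. ∎

### 2.4. End of the proof

Put $\Delta=\operatorname{div}\mu-K-B\ge0$. It is homogeneous, so it defines a $\mathbb Q$-divisor on $X$. Multiplication by $\mu$ identifies $A^+(K+B+\Delta)$ with $A^+$. By §2.1, the pair $(X,B+\Delta)$ is stably +-regular, and $(\operatorname{Spec}R_{\mathfrak m},B+\Delta)$ is globally +-regular.

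Since $K+B+\Delta\sim_{\mathbb Q}0$ on $\operatorname{Spec}R$, we have $K_X+B+\Delta\sim_{\mathbb Q}-aH$ for some $a\in\mathbb Q$. Both pairs thus have $\mathbb Q$-Cartier log canonical divisor, so they are klt by [BMP+, Proposition 6.10]. If $n=0$, then $X$ is affine and we are done.

If $n\ge1$, let $q\colon Z=\operatorname{Spec}_X\bigoplus_{m\ge0}\mathcal O(mH)\to X$, with zero section $Z_0$. The birational morphism $Z\to\operatorname{Spec}R$ contracts $Z_0$. From $K_Z+Z_0\sim q^*K_X$ and $Z_0\sim-q^*H$ we get
$$K_Z+q^*(B+\Delta)+(1-a)Z_0\sim_{\mathbb Q}0.$$
So $a$ is the log discrepancy of $Z_0$, and $a>0$. This proves Theorem A. ∎

## 3. A connectedness property

In this section $k$ is algebraically closed of any characteristic, and $X=X_t$. Let $C\in|-K_X|$ be the strict transform of the triangle $xyz=0$. It is a cycle of three $(-2)$-curves, and it has degree $0$ on each of its components.

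**Lemma 3.1.** *Every complete curve in $X$ meets $C$.*

*Proof.* The exceptional curves meet $C$. Any other curve disjoint from $C$ comes from a plane curve $F=0$ that meets the triangle only in the nine chosen points. Then $F(0,y,z)$ is a nonzero constant times a product of factors $z-t^jy$, and similarly on the other two sides. So each of
$$\frac{F(0,1,0)}{F(0,0,1)},\qquad\frac{F(0,0,1)}{F(1,0,0)},\qquad\frac{F(1,0,0)}{F(0,1,0)}$$
is, up to sign, a positive power of $t$. Their product is $1$, but $t$ is not a root of unity. ∎

**Proposition 3.2.** *Let $\pi\colon Y\to X$ be finite and surjective, with $Y$ normal and integral. For every connected finite étale cover $C'\to C$, the scheme $\pi^{-1}(C)\times_CC'$ is connected.*

*Proof.* Purely inseparable covers are universal homeomorphisms, and connectedness passes to images. So we may assume that $\pi$ is Galois, with group $G$.

**Step 1: $G$ is generated by the stabilizers of closed points of $\pi^{-1}(C)$.** These stabilizers generate a normal subgroup $G_0$, and $Y/G_0\to X$ is étale over $C$. By purity of the branch locus and Lemma 3.1, it is étale everywhere. Since $X$ is simply connected, $G_0=G$.

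**Step 2: $\pi^{-1}(C)$ has at most two connected components.** We use the Albanese argument for disjoint divisors, as in [To]. Let $\widetilde Y\to Y$ be a resolution, and write the pullback of $C$ as $D_1+\dots+D_r$, with connected and pairwise disjoint supports. Each $D_i$ is nef with $D_i^2=0$. By the Hodge index theorem, the $D_i$ are numerically proportional.

Suppose $r\ge3$. Choose integers $a,b>0$ with $\mathcal L=\mathcal O(aD_2-bD_3)\in\operatorname{Pic}^0(\widetilde Y)$. This bundle is trivial on $D_1$. We claim that some nonconstant morphism from $\widetilde Y$ to a projective variety contracts $D_1$ to a point.

If $\mathcal L$ is torsion, a multiple of $aD_2-bD_3$ is the divisor of a function. This function is a morphism to $\mathbb P^1$ that misses $0$ and $\infty$ on $D_1$, so it contracts $D_1$.

If $\mathcal L$ is not torsion, let $\Gamma_j$ be the normalized components of $D_1$. The map $\operatorname{Pic}^0(\widetilde Y)_{\rm red}\to\prod\operatorname{Pic}^0(\Gamma_j)$ has infinite kernel. So the dual map $\prod\operatorname{Jac}(\Gamma_j)\to\operatorname{Alb}(\widetilde Y)$ has nonzero cokernel. The induced morphism from $\widetilde Y$ to this cokernel proves the claim.

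Let $F\neq0$ be the pullback of a general hyperplane under this morphism. It misses $D_1$, so $F\cdot D_i=0$ for all $i$. No component of $F$ lies in any $D_i$ or is exceptional over $Y$. Hence $F$ misses every $D_i$, and its image in $X$ contradicts Lemma 3.1.

**Step 3.** The group $G$ permutes the connected components of $\pi^{-1}(C)$ transitively. A point stabilizer preserves one component, and hence all of them, since there are at most two. By Step 1, $\pi^{-1}(C)$ is connected.

Now $G$ acts on $W=\pi^{-1}(C)\times_CC'$ through the first factor. The fibres of $W\to C'$ are the orbits, so $G$ is transitive on the connected components of $W$. Each component surjects onto $\pi^{-1}(C)$. An element fixing $y\in\pi^{-1}(C)$ fixes every point of $W$ over $y$, so it preserves every component. By Step 1, $W$ is connected. ∎

From now on, $C'\to C$ is the connected $\mathbb Z/p$-torsor given by a cycle of $3p$ lines. It is Zariski locally trivial. Proposition 3.2 gives:

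> $(*)$ For no finite surjection $\pi\colon Y\to X$ with $Y$ normal and integral does $C'$ become trivial over $\pi^{-1}(C)$.

## 4. Proof of Theorem B

None of the three schemes has a log Fano boundary, because $-K_{X_t}$ is not big. It remains to show that they are splinters. It suffices to test normal integral covers. Moreover, splitting is the surjectivity of
$$\operatorname{Hom}(\pi_*\mathcal O_Y,\mathcal O_X)\to H^0(X,\mathcal O_X),$$
so it can be checked after a faithfully flat extension of the base ring.

### 4.1. The surface

We may assume $k$ is algebraically closed. For a $p$-linear endomorphism $F$ of a finite-dimensional $k$-vector space, $F-1$ is surjective. Hence taking $F$-fixed vectors is exact on such spaces. Likewise, for any proper $k$-scheme $W$, the Artin–Schreier sequence gives
$$H^1_{\text{ét}}(W,\mathbb Z/p)=H^1(W,\mathcal O_W)^{F=1}.$$

Let $0\ne c\in H^1(C,\mathcal O_C)$ be the class of $C'$. Since $H^1(X,\mathcal O_X)=0$, its coboundary $\eta$ generates $H^2(X,\mathcal O(-C))=H^2(X,\omega_X)$.

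Suppose $\mathcal O_X\to\pi_*\mathcal O_Y$ does not split. By Serre duality, $\eta$ dies in $H^2(Y,\mathcal O(-\pi^*C))$. So $\pi^*c$ lies in the image of
$$H^1(Y,\mathcal O_Y)\to H^1(\pi^*C,\mathcal O_{\pi^*C}).$$
Being $F$-fixed, it has an $F$-fixed preimage. Thus the pullback of $C'$ extends to a $\mathbb Z/p$-torsor $Y'\to Y$. A connected component of $Y'$ contradicts $(*)$. ∎

### 4.2. Models

Let $U=\mathbb P^1_{\mathbb F_p}$ with coordinate $t$, or let $U=\operatorname{Spec}\mathbb Z$ with $t=2$. Starting from $\mathbb P^2_U$, successively blow up the closures of the nine points of the generic fibre. Each centre is a section of a smooth morphism. We obtain a smooth projective morphism $f\colon\mathcal X\to U$ with generic fibre $X_t$.

Let $\mathcal C_0\subset\mathbb P^2_U$ be the coordinate triangle. At each blow-up, pull back the current divisor and subtract the exceptional divisor. The result stays effective, because the centre lies on the current divisor. We obtain an effective divisor $\mathcal C\in|-K_{\mathcal X/U}|$ and a morphism $\mathcal C\to\mathcal C_0$.

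### 4.3. The threefold

Let $U=\mathbb P^1_{\mathbb F_p}$, and let $\pi\colon Y\to\mathcal X$ be a finite cover. By §4.1 it splits on the generic fibre. So for some effective divisor $D$ on $U$, there is a map $\varphi\colon\pi_*\mathcal O_Y\to\mathcal O_{\mathcal X}(f^*D)$ with $\varphi(1)=1$.

For $q=p^e\gg0$, the line $\mathbb P^1$ has a splitting of $F^e$ whose associated section of $\omega^{1-q}$ vanishes on $D$. Take its product with the splitting $(xyz)^{q-1}$ of $\mathbb P^2$. As a rational section of $\omega_{\mathcal X}^{1-q}$, the product has divisor at least $(q-1)\mathcal C+f^*D$. It therefore defines $\psi\colon F^e_*\mathcal O_{\mathcal X}(f^*D)\to\mathcal O_{\mathcal X}$ with $\psi(1)=1$. The composite
$$\pi_*\mathcal O_Y\to F^e_*\pi_*\mathcal O_Y\xrightarrow{F^e_*\varphi}F^e_*\mathcal O_{\mathcal X}(f^*D)\xrightarrow{\ \psi\ }\mathcal O_{\mathcal X}$$
is the required splitting. ∎

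### 4.4. The model over $\mathbb Z$

Let $U=\operatorname{Spec}\mathbb Z$. It suffices to treat the base change to $V=W(\overline{\mathbb F}_p)$ for each $p$. We keep the notation $\mathcal X,\mathcal C,\mathcal C_0$ for these base changes.

The cycle of $3p$ lines is a $\mathbb Z/p$-torsor over $\mathcal C_0$. Lift its Artin–Schreier class on the special fibre to a generator $c$ of $H^1(\mathcal C_0,\mathcal O)\cong V$. The coboundary of $c$ generates $H^2(\mathbb P^2_V,\omega)$. It pulls back to a generator $\eta$ of $H^2(\mathcal X,\mathcal O(-\mathcal C))$, which is the coboundary of $c|_{\mathcal C}$.

Suppose a finite cover $\pi\colon \mathcal Y\to\mathcal X$ does not split. Duality gives
$$\operatorname{Hom}(\pi_*\mathcal O_{\mathcal Y},\mathcal O_{\mathcal X})=\operatorname{Hom}_V\big(H^2(\mathcal Y,\mathcal O(-\pi^*\mathcal C)),V\big).$$
So $\pi^*\eta$ is divisible by $p$ modulo torsion.

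Pass to the absolute integral closure $\mathcal X^+$, and let $\mathcal C^+$ be the pullback of $\mathcal C$. Consider the exact sequence
$$H^1(\mathcal X^+,\mathcal O)\to H^1(\mathcal C^+,\mathcal O)\to H^2(\mathcal X^+,\mathcal O(-\mathcal C^+))\to H^2(\mathcal X^+,\mathcal O).$$
By [Bh, Theorem 1.2(3)], $H^i(\mathcal X^+,\mathcal O/p)=0$ for $i>0$. So the first term is $p$-divisible and the last is torsion-free. It follows that $c$ is divisible by $p$ modulo torsion in $H^1(\mathcal C^+,\mathcal O)$. After enlarging $\mathcal Y$, the same holds in $H^1(\pi^*\mathcal C,\mathcal O)$.

Apply the reduced fibre theorem [BLR] to the closure of the reduced generic fibre of $\pi^*\mathcal C$. After a finite extension $V'$ of $V$, it gives a finite modification $\mathcal D$ that has the same generic fibre, is flat over $V'$, and has reduced special fibre $\mathcal D_s$.

Idempotents lift, so $H^0(\mathcal D,\mathcal O)\to H^0(\mathcal D_s,\mathcal O)$ is surjective. Hence $H^1(\mathcal D,\mathcal O)$ is torsion-free. Thus $c$ is divisible by $p$ on $\mathcal D$ and vanishes on $\mathcal D_s$. The torsor is therefore trivial on $\mathcal D_s$, and by proper base change it is trivial on $\mathcal D$.

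So $C'$ becomes trivial on the geometric generic fibre of $\pi^{-1}(\mathcal C)$. This contradicts $(*)$ in characteristic $0$, applied to a component of the geometric generic fibre of $\mathcal Y$. ∎

## 5. Proof of Theorem C

Let $X=X_t$, and let $\mathfrak m\subset R$ be the homogeneous maximal ideal. We first show that the completion $\widehat R$ is a splinter. This needs more than §4.1, because finite extensions of $\widehat R$ need not come from covers of $X$.

Let $Z\to\operatorname{Spec}\widehat R$ be the base change of the resolution $\operatorname{Spec}_X\bigoplus_{m\ge0}L^m\to\operatorname{Spec}R$. It has a projection $q\colon Z\to X$ and exceptional divisor $E\cong X$, with $\mathcal O(-E)=q^*L$.

For a normal domain $S$ finite over $\widehat R$, let $\pi\colon Y\to Z$ be the normalization in $\operatorname{Frac}S$. Put
$$D=\pi^*E,\qquad M=\pi^*q^*C.$$
A superscript $\circ$ denotes the complement of $D$, so $Y^\circ$ is the punctured spectrum of $S$. The divisors $D$ and $M$ have no common component, and $aM-D$ is ample for every $a\ge0$.

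Suppose $\widehat R\to S$ does not split.

**Step 1: after enlarging $S$, the torsor $C'$ is trivial over $M^\circ$.** The class $\eta$ of §4.1 generates the socle of
$$H^3_{\mathfrak m}(\omega_R)=\bigoplus_mH^2(X,\omega_X\otimes L^m).$$
By local duality, it dies in $H^3_{\mathfrak m}(\omega_R\otimes S)=H^2(Y^\circ,\mathcal O(-M))$. So $c|_{M^\circ}$ comes from $H^1(Y^\circ,\mathcal O)=H^2_{\mathfrak m}(S)$. Since $H^2_{\mathfrak m}(\widehat R^+)=0$ by [HH], we may enlarge $S$ and assume $c|_{M^\circ}=0$.

The torsor on $M^\circ_{\rm red}$ is then given by an equation $u^p-u=\alpha$ with $\alpha\in H^0(M^\circ_{\rm red},\mathcal O)$. This ring lies in the normalization of a reduced quotient of $S$ of pure dimension two. It is therefore finite over $S$, and is a product of complete local rings with residue field $k$. By Hensel's lemma the equation has a solution.

**Step 2: the obstruction to extending a section is killed by small powers.** Fix a section of the torsor over $M^\circ$. In Zariski local trivializations along $M$, it is given by locally constant $\mathbb F_p$-valued functions $\varphi$ on open subsets of $M^\circ$. On overlaps, these differ by locally constant functions on $M$.

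Let $j\colon Y^\circ\to Y$ be the inclusion. Since $Y$ is normal, $\mathcal O_{nM}$ has no sections supported on $D$. For every $n\geq 1$, the functions $\varphi$ therefore define a class
$$\xi_n\in H^0\big(Y,\ j_*j^*\mathcal O_{nM}/\mathcal O_{nM}\big)=H^1_D(Y,\mathcal O_{nM}).$$
Fix $0\neq s\in\mathfrak m$. We claim that for every $a\ge1$,
$$s^{2b}\xi_{ab}=0\quad\text{for all }b\gg0.\tag{6}$$

Let $\omega_Y^\bullet$ be the normalized dualizing complex. The scheme $Y^\circ$ is normal of dimension two, hence Cohen–Macaulay. So for $i\le2$ the sheaves $\mathcal H^{-i}(\omega_Y^\bullet)$ are supported on $D$, and are killed by a fixed power $s^{e}$.

By duality and Serre vanishing, for each $a\ge0$ and all $b\gg0$, the module $H^i_D(Y,\mathcal O(bD-abM))$ is Matlis dual to
$$H^0\big(Y,\mathcal H^{-i}(\omega_Y^\bullet)\otimes\mathcal O(b(aM-D))\big).$$
It is therefore killed by $s^{e}$ when $i\le2$. Hence $s^{2e}$ kills the middle term of the exact sequence
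$$H^1_D(\mathcal O(bD))\to H^1_D(\mathcal O_{abM}(bD))\to H^2_D(\mathcal O(bD-abM)).$$
Multiplication by $s^b$ on $\mathcal O_{abM}$ factors through $\mathcal O_{abM}(bD)$. Thus $s^{b+2e}\xi_{ab}=0$, which proves (6).

**Step 3: the section extends over $M$.** If it does not, there is a point $y$ lying on two components of $M$ along which $\varphi$ takes distinct values $\lambda_1,\lambda_2\in\mathbb F_p$. Let $\mathfrak p_1,\mathfrak p_2$ be the corresponding primes of the local ring $(\mathcal O_{Y,y},\mathfrak n)$.

By (6), there is $u\in\mathcal O_{Y,y}$ with $u\equiv\lambda_is^{2b}$ modulo $\mathfrak p_i^{(ab)}$ for $i=1,2$. Hence
$$s^{2b}\in\mathfrak p_1^{(ab)}+\mathfrak p_2^{(ab)}.$$

In an excellent normal domain, the symbolic and ordinary powers of a prime are linearly equivalent [Sw]. So there is $h$ with $\mathfrak p_i^{(hn)}\subset\mathfrak p_i^n\subset\mathfrak n^n$ for all $n$ and $i=1,2$. Let $v$ be a $\mathbb Z$-valued valuation centred at $\mathfrak n$, and take $a=h(2v(s)+1)$. We get $2b\,v(s)\ge b(2v(s)+1)$, a contradiction.

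**Step 4: conclusion.** The torsor $C'$ is now trivial over $M$. Let $Y_1$ be the normalization of an irreducible component of $D$. It is finite and surjective over $E\cong X$, and the preimage of $C$ in it maps to $M$. This contradicts $(*)$.

So $\widehat R$ is a splinter. By faithful flatness, so is $R_{\mathfrak m}$. All other local rings of $R$ are regular, so $R$ is a splinter.

If $R$ were strongly $F$-regular, then $X$ would be globally $F$-regular [SS, Proposition 5.3], and $-K_X$ would be big [SS, Corollary 4.5]. So $R$ is not strongly $F$-regular. Weak and strong $F$-regularity agree for finitely generated $\mathbb N$-graded algebras over an $F$-finite field [LS], so $R$ is not weakly $F$-regular.

Finally, suppose $(\operatorname{Spec}R,\Delta)$ is klt. Let $a>0$ be the log discrepancy of $E$, and let $\Delta_Z$ be the strict transform of $\Delta$. Restricting $K_Z+\Delta_Z+(1-a)E$ to $E$ gives
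$$-K_X\equiv aL+\Delta_Z|_E.$$
Then $-K_X$ is big, a contradiction. ∎
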